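\documentclass[11pt]{article}
\usepackage[margin=1.1in,a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title{The Thermodynamic Limit of Semi-Discrete Optimal Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the quadratic optimal transport from the Lebesgue measure to the points of a Poisson process in a cube or torus of side $L$, in dimension $d\ge2$. We prove that, almost surely and after a common translation, the cells of the optimal map converge as $L\to\infty$ to a tessellation determined by the points alone. The rate is polynomial, and is $L^{-1+\eps}$ in the plane. This settles the problem of the thermodynamic limit raised by Goldman, Huesmann and Otto; in the plane, only subsequential limits in law were known. We also classify all locally optimal maps from the Lebesgue measure to the Poisson process. Both results rest on a large-scale $C^{1,\alpha}$ estimate for the difference of two solutions of a Monge--Amp\`ere equation whose right-hand side is an arbitrary measure. The ellipticity behind it comes from the Pr\'ekopa--Leindler argument that Chizat, Delalande and Va\v{s}kevi\v{c}ius used to analyze Sinkhorn's algorithm.
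\end{abstract}

\section{Introduction}

This paper concerns the large-volume behavior of the semi-discrete matching problem
\begin{equation}\label{eq:matching}
\inf\Big\{\int_{Q_L}\dist(x,T(x))^2\dd x\ :\ T_\#(\kappa_L\,\mathrm{d}x|_{Q_L})=\mu|_{Q_L}\Big\}.
\end{equation}
In this formula $\mu=\sum_{y\in Y}\delta_y$ is a Poisson point process of unit intensity on $\R^d$ with $d\ge2$, $L$ is an integer, $Q_L=[-L/2,L/2)^d$ and $\kappa_L=\mu(Q_L)/L^d$. The distance is either the Euclidean one (the \emph{cube}) or that of $\R^d/L\mathbb{Z}^d$ (the \emph{torus}). The minimizer $T_L$ is unique, and on the torus we lift it to $\R^d$. Up to a null set, the preimage of a point $y$ is a compact convex polytope $V^L_y$, its \emph{cell}. The problem of the thermodynamic limit asks whether the cells stabilize as $L\to\infty$.

What is known depends on the dimension. For $d\ge3$ the cost per unit volume is finite, and Huesmann and Sturm \cite{HS} proved that there is a unique equivariant transport of least mean cost. For $d=2$ the cost per unit volume grows like $\log L$ \cite{AKT,AST}, and that approach is not available. Goldman, Huesmann and Otto \cite{GHO18} showed that the planar maps become tight once a shift is subtracted, and obtained infinite-volume couplings as limits in law along subsequences. This does not tell whether the limit is unique, or whether it is a function of the points. In the introduction of \cite{GHO21} they name the thermodynamic limit as a further goal, and they identify the obstacle: one has to control how the optimal coupling reacts when distant points are moved.

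We provide this control and deduce that the limit exists. Let $y_0$ be the point of $Y$ nearest to the origin, let $b_L$ be the barycenter of $V^L_{y_0}$, and let $d_H$ denote the Hausdorff distance.

\begin{theorem}\label{thm:limit}
Almost surely, there is a tessellation $(V_y)_{y\in Y}$ of $\R^d$ by convex polytopes of unit volume, the same for the cube and for the torus, such that for every $y\in Y$, every $\eps>0$ and all large $L$,
\[
d_H\big(V^L_y-b_L,\ V_y\big)\le C\,L^{-\frac{4}{d+2}+\eps},\qquad C=C(\mu,y,\eps).
\]
\end{theorem}

The limit also has an intrinsic description. Call $T:\R^d\to\R^d$ \emph{locally optimal} if it pushes the Lebesgue measure to $\mu$ and is the gradient of a convex function. Let $\mathcal{S}$ be the set of symmetric positive definite matrices of determinant one. The next result assumes no stationarity, integrability or growth of $T$.

\begin{theorem}\label{thm:classification}
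Almost surely, the following holds. For every $A\in\mathcal{S}$ there is a locally optimal map with $T_A(x)=Ax+o(|x|)$ at infinity, and every locally optimal map equals $T_A(\cdot+b)$ for some $A\in\mathcal{S}$ and $b\in\R^d$. Up to a common translation, the $V_y$ are the cells of $T_I$.
\end{theorem}

Both theorems follow from deterministic statements about the equation $\det D^2v=\mu$, given in Section~\ref{sec:main}. The difference of two solutions solves a linear equation in divergence form. When $\mu$ is singular, its coefficients have no pointwise bound from above or below. We replace the lower bound by the central estimate of Chizat, Delalande and Va\v{s}kevi\v{c}ius \cite[Proposition~5.1]{CDV}. They deduce from the Pr\'ekopa--Leindler inequality that the Hessian of the Kantorovich functional dominates a variance, with a constant that depends on the oscillation of the potentials and not on the target measure. On a ball of radius $s$ the relevant oscillation is of order $s^2$. Their argument therefore gives a Poincar\'e inequality with the Euclidean scaling on all large balls, however degenerate $\mu$ is. In \cite{CDV} strong concavity produces a contraction from one iteration to the next. Here it produces a contraction from one scale to the next.

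\subsection{Comparison with related work}

Work on \eqref{eq:matching} is of two kinds. The first kind concerns the cost. It includes the predictions of \cite{CLPS}, the planar asymptotics of \cite{AST,AGGT}, the comparison of boundary conditions in \cite{HW}, and the limit laws of \cite{FM,Feng}. The second kind concerns the map, which is compared with the solution of a Poisson equation or of a nonlinear analogue \cite{AGT,GHO18,GHO21,GKT}. The errors in these comparisons are at least of the size of a cell, so they do not identify the cells. Some recentering is needed in the plane; see \cite{HMO}, which rules out stationary locally optimal matchings of two Poisson processes. To our knowledge, Theorem~\ref{thm:limit} is the first convergence result for the planar cells, and its rate and Theorem~\ref{thm:classification} are new in all dimensions $d\ge2$.

Theorem~\ref{thm:classification} is an analogue, for random atomic data, of the theorem of J\"orgens, Calabi and Pogorelov. Such analogues are known for compactly supported perturbations of the Lebesgue measure \cite{CL03}, for periodic densities \cite{CL04}, and for periodic measures \cite{JLTT}. The regularity theory of Caffarelli and Guti\'errez \cite{CG} for the linearized equation needs an absolutely continuous Monge--Amp\`ere measure with a quantitative doubling property. Our Proposition~\ref{prop:difference} allows any measure, and concludes only at large scales and in $L^2(\mu)$.

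Several ingredients are borrowed. For the linear cost, the strong-concavity estimate of \cite{CDV} goes back to \cite{Del,DM}. Without regularization it is a form of the Brascamp--Lieb inequality, whose derivation from the Pr\'ekopa--Leindler inequality is in \cite{BL}. Letrouit and M\'erigot \cite{LMe} apply such estimates on small cubes and glue them. The resulting stability bounds, including the sharp ones of \cite{LMa,Ruan}, are global and give no decay with the distance to the perturbation. Our iteration follows the compactness scheme of Avellaneda and Lin \cite{AL}, and asking for ellipticity only above a given scale is in the spirit of \cite{AK}. Propositions~\ref{prop:flat} and~\ref{prop:matrix} adapt arguments of \cite{Caf,CL03}, and a version of the former for rough measures is in \cite{GHO18}. The new step is Proposition~\ref{prop:difference}.

\subsection{Paper outline}
Section~\ref{sec:background} fixes notation and recalls the standard facts that we use. Section~\ref{sec:main} states the deterministic theorem and reduces it to three propositions. The main one is proved in Sections~\ref{sec:concavity} and~\ref{sec:onestep}, and the other two in the Appendix. Section~\ref{sec:poisson} treats Poisson points and proves Theorem~\ref{thm:limit}.

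\section{Background and notation}\label{sec:background}

\subsection{General conventions}
We write $B(z,s)$ for the open ball, $B_s=B(0,s)$, and $|E|$ for the Lebesgue measure of $E$. The letter $\ell$ always denotes an affine function. Unless stated otherwise, constants $C,c>0$ depend only on $d$.

\subsection{Monge--Amp\`ere measures and transport maps}\label{sec:dictionary}
The Monge--Amp\`ere measure of a convex function $v$ is $\MA(v)(E)=|\partial v(E)|$. If $T=\nabla u$ is locally optimal, then the Legendre transform $v=u^*$ satisfies $\MA(v)=\mu$, and it is finite when the convex hull of $\spt\mu$ is $\R^d$. The cell of $y$ is $\partial v(y)$, so adding an affine function to $v$ translates all cells. Conversely, if $v$ is superlinear and $\MA(v)=\mu$, then $\nabla v^*$ pushes the Lebesgue measure to $\mu$. In particular $\nabla v^*(x)\in\spt\mu$ for almost every $x$, and hence
\begin{equation}\label{eq:support}
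v^*(x)=\sup_{y\in\spt\mu}\big(x\cdot y-v(y)\big)\qquad\text{for all }x.
\end{equation}
By convexity, $v(y)=\frac12Ay\cdot y+o(|y|^2)$ if and only if $\nabla v^*(x)=A^{-1}x+o(|x|)$.

We use the following classical facts \cite{Fig}. In them, $S$ is a bounded open convex set.
\begin{itemize}
\item[(M1)] If $v\le w$ in a bounded open set $\Omega$ with equality on $\partial\Omega$, then $\MA(w)(\Omega)\le\MA(v)(\Omega)$. If $\MA(v)\ge\MA(w)$ in $S$ and $v\le w$ on $\partial S$, then $v\le w$ in $S$. Also, $\MA(v+w)\ge\MA(v)+\MA(w)$.
\item[(M2)] If $v=0$ on $\partial S$, then $|v(y)|^d\le C\operatorname{diam}(S)^{d-1}\dist(y,\partial S)\,\MA(v)(S)$.
\item[(M3)] Every finite measure on $S$ is $\MA(v)$ for a convex $v$ that vanishes on $\partial S$. Locally uniform convergence of convex functions implies weak convergence of their Monge--Amp\`ere measures.
\item[(M4)] If $B_{1/d}\subset S\subset B_1$, $\MA(w)=\mathrm{d}y$ and $w=0$ on $\partial S$, then $w$ is smooth. At distance at least $s$ from $\partial S$, its derivatives of each order and $(D^2w)^{-1}$ are bounded in terms of $d$, $s$ and the order.
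\end{itemize}

\subsection{Flatness and discrepancy}
The \emph{flatness} of a convex function at scale $\rho$ is
\[
F_v(\rho)=\rho^{-2}\inf_\ell\big\|v-\tfrac12|y|^2-\ell\big\|_{L^\infty(B_\rho)}.
\]
It satisfies $F_v(\rho)\le(\rho'/\rho)^2F_v(\rho')$ for $\rho\le\rho'$. Suppose that $F_v(\rho)\le\delta\le1/16$, and subtract from $v$ an optimal $\ell$. Difference quotients of step $2\sqrt\delta\rho$ give
\begin{equation}\label{eq:gradient}
|p-y|\le2\sqrt\delta\,\rho\qquad\text{for }y\in B_{\rho/2},\ p\in\partial v(y).
\end{equation}
Next, if $|p-y|\le\eta$ for all $y\in\overline B(z,s)$ and $p\in\partial v(y)$, then
\begin{equation}\label{eq:cover}
B(z,s-\eta)\subset\partial v(B(z,s))\subset B(z,s+\eta).
\end{equation}
Indeed, for $x\in B(z,s-\eta)$ the maximum of $y\mapsto x\cdot y-v(y)$ over $\overline B(z,s)$ cannot be attained on the boundary, where $(x-p)\cdot(y-z)<0$. In particular, if $F_v(\rho)\le2^{-12}$, then $\MA(v)$ charges every ball of radius $\rho/16$ centered in $B_{\rho/4}$, so that
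\begin{equation}\label{eq:hyperplane}
\spt\MA(v)\cap B_\rho\ \text{ is not contained in a hyperplane.}
\end{equation}

The \emph{discrepancy} of a Radon measure $\mu$ on $\R^d$ is
\[
D(\mu)=\sup\Big\{\Big|\int f\dd\mu-\int f\dd y\Big|\ :\ \Lip(f)\le1,\ \spt f\subset B_2\Big\}.
\]
For an invertible affine map $\Phi$ we set $\mu_\Phi(E)=\mu(\Phi(E))/|\det\Phi|$, and we write $\mu_\rho$ when $\Phi(y)=\rho y$. If $\MA(v)=\mu$, then $|\det\Phi|^{-2/d}\,v\circ\Phi$ has Monge--Amp\`ere measure $\mu_\Phi$. The following lemma is proved in Appendix~\ref{app:stability}.

\begin{lemma}\label{lem:stability}
Let $S\subset B_1$ be open and convex, and let $D(\mu)\le1$. Let $v,w$ be convex and vanish on $\partial S$, with $\MA(v)=\mu$ and $\MA(w)=\mathrm{d}y$ in $S$. Then $\|v-w\|_{L^\infty(S)}\le C\,D(\mu)^{\omega}$, where $\omega=1/(d^2+2d+2)$.
\end{lemma}

\subsection{The linearized equation}\label{sec:linearized}
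A \emph{smooth pair} consists of two functions $v_0,v_1$ that are smooth on a closed ball, have positive definite Hessians, and satisfy $\det D^2v_0=\det D^2v_1$. It is \emph{$\eta$-flat} if the ball is $\overline B_1$ and $|\nabla v_i(y)-y|\le\eta$ there for $i=0,1$. We set $h=v_1-v_0$, $v_t=v_0+th$ and
\[
m_t=\det D^2v_t,\quad U_t=m_t(D^2v_t)^{-1},\quad m=\int_0^1m_t\dd t,\quad U=\int_0^1U_t\dd t,\quad\Gamma(f)=U\nabla f\cdot\nabla f.
\]
Concavity of $\det^{1/d}$ gives $m_t\ge m_0$. If the pair is $\eta$-flat, then $|\nabla v_t(y)-y|\le\eta$ for all $t\in[0,1]$.

The cofactor matrix $U_t$ is divergence-free, so $\dv(U_t\xi)=\tr(U_tD\xi)$ for every vector field $\xi$. Since $m_1-m_0=\tr(UD^2h)$, we get
\begin{equation}\label{eq:linear}
\dv\big(U\nabla(h-\ell)\big)=0\qquad\text{for every }\ell.
\end{equation}
Testing with $\varphi^2(h-\ell)$, where $\varphi$ is a cutoff, yields Caccioppoli's inequality
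\begin{equation}\label{eq:caccioppoli}
\int\varphi^2\,\Gamma(h-\ell)\le4\int|h-\ell|^2\,|\nabla\varphi|^2\tr U.
\end{equation}
The \emph{excess} of the pair is $E(s)=\min_\ell s^{-d}\int_{B_s}\Gamma(h-\ell)$. Adding affine functions to $v_0$ or $v_1$ changes none of $m$, $U$, $E$.

\section{Main result: entire solutions with rough data}\label{sec:main}

Our main result applies to every measure that approaches the Lebesgue measure at large scales with a polynomial rate.

\begin{theorem}\label{thm:main}
Let $\mu$ be a Radon measure on $\R^d$, and assume that
\begin{itemize}
\item[$(A_1)$] there are $K,\beta>0$ such that $D(\mu_\rho)\le K\rho^{-\beta}$ for all $\rho\ge1$.
\end{itemize}
Then the following statements hold.
\begin{enumerate}
\item For every $A\in\mathcal{S}$ there is a convex function $v_A$ on $\R^d$ with $\MA(v_A)=\mu$ and $v_A(y)=\frac12Ay\cdot y+o(|y|^2)$. It is unique up to the addition of an affine function.
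\item Let $R_k\to\infty$, and let $v_k$ be convex on $B_{R_k}$ with $\MA(v_k)=\mu$ there and $F_{v_k}(R_k)\to0$. Then $v_k-\ell_k\to v_I$ locally uniformly, for suitable $\ell_k$.
\item Every convex $v:\R^d\to\R$ with $\MA(v)=\mu$ is of the form $v_A+\ell$, provided that $\mu$ satisfies the stronger assumption
\begin{itemize}
\item[$(A_2)$] there are $K,\beta>0$ such that $D(\mu_\Phi)\le K|\det\Phi|^{-\beta}$ for all affine maps $\Phi$ with $B_1\subset\Phi(B_1)$.
\end{itemize}
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
By Lemma~\ref{lem:poisson} below, the Poisson process satisfies $(A_2)$ almost surely. Its support meets every half-space. By Section~\ref{sec:dictionary}, Theorem~\ref{thm:main} then gives the classification, with $T_A=\nabla v_{A^{-1}}^*$. In Section~\ref{sec:poisson}, $V_y$ is constructed as a translate of $\partial v_I(y)$.
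\end{proof}

\begin{remark}
Assumption $(A_1)$ is preserved by affine maps of determinant $\pm1$, with a different $K$. By uniqueness, the tessellation $(V_y)$, taken modulo translations, therefore commutes with isometries. By Theorem~\ref{thm:limit} it is a measurable function of $\mu$. The shapes of the cells and their relative positions are thus stationary factors of the Poisson process, also when $d=2$.
\end{remark}

\begin{remark}
The linearization of \cite{CLPS} suggests that the best rate in Theorem~\ref{thm:limit} is $L^{-d/2}$. Our exponent matches this for $d=2$, but we prove no lower bound. We do not treat the matching of two discrete samples, since the Pr\'ekopa--Leindler inequality is applied to the continuous marginal.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}

We combine three propositions. The first one says that two flat solutions with the same data near the origin differ there by little more than an affine function, whatever the data are far away. It makes no assumption on $\mu$ beyond the flatness of the solutions, and it is linear in $v_1-v_0$.

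\begin{proposition}\label{prop:difference}
For every $\alpha\in(0,1)$ there are $\delta\in(0,2^{-12}]$ and $C$, depending only on $d$ and $\alpha$, with the following property. Let $v_0,v_1$ be convex on $B_R$ with the same Monge--Amp\`ere measure $\mu$. Suppose that $F_{v_i}(\rho)\le\delta$ for $i=0,1$ and all $\rho\in[r,R]$, where $r>0$. Then, for $r\le\rho\le R/32$,
\[
\inf_\ell\Big(\rho^{-d}\int_{B_\rho}|v_1-v_0-\ell|^2\dd\mu\Big)^{1/2}\le C\Big(\frac\rho R\Big)^{1+\alpha}\inf_\ell\|v_1-v_0-\ell\|_{L^\infty(B_R)}.
\]
\end{proposition}

The other two concern a single solution. They are proved in Appendices~\ref{app:flat} and~\ref{app:matrix}.

\begin{proposition}\label{prop:flat}
Assume $(A_1)$. There are $\gamma\in(0,1)$, $\delta_*>0$, $r_*\ge1$ and $C$, depending only on $d,K,\beta$, with the following property. If $v$ is convex on $B_R$, $\MA(v)=\mu$ there and $F_v(R)\le\delta_*$, then
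\[
F_v(\rho)\le C\big(F_v(R)+\rho^{-\gamma}\big)\qquad\text{for }r_*\le\rho\le R.
\]
\end{proposition}

\begin{proposition}\label{prop:matrix}
Assume $(A_2)$. If $v:\R^d\to\R$ is convex and $\MA(v)=\mu$, then $v(y)=\frac12Ay\cdot y+o(|y|^2)$ for some $A\in\mathcal{S}$.
\end{proposition}

We now prove the theorem. Statement 3 follows from statement 1 and Proposition~\ref{prop:matrix}. In statement 1 we may take $A=I$, after a linear change of variables of determinant one. Constants may depend on $K$ and $\beta$.

\medskip\noindent\textbf{Uniqueness.}
Let $v_0,v_1$ be two solutions. Since $F_{v_i}(R)\to0$, Proposition~\ref{prop:flat} gives $F_{v_i}(\rho)\le C\rho^{-\gamma}$ for $\rho\ge r_*$. Choose $\alpha\in(1-\gamma,1)$. The hypotheses of Proposition~\ref{prop:difference} then hold for some $r$ and all $R$. For fixed $\rho\ge r$, the right-hand side in that proposition is $O(R^{1-\alpha-\gamma})$, which tends to zero. Hence $v_1-v_0$ coincides with an affine function on $\spt\mu\cap B_\rho$. By \eqref{eq:hyperplane}, this function $\ell$ does not depend on $\rho$. By \eqref{eq:support}, $v_1-\ell$ and $v_0$ have the same Legendre transform, so they are equal.

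\medskip\noindent\textbf{Convergence.}
Let $v_k$ be as in statement 2, and let $\ell_k$ be the projection of $v_k-\frac12|y|^2$ onto the affine functions in $L^2(B_1)$. By Proposition~\ref{prop:flat}, the convex functions $v_k-\ell_k$ are locally uniformly bounded. Any locally uniform limit $v$ of a subsequence satisfies $\MA(v)=\mu$ and $F_v(\rho)\le C\rho^{-\gamma}$ for $\rho\ge r_*$. The optimal affine functions at scales $\rho$ and $2\rho$ differ by at most $C\rho^{2-\gamma}$ on $B_\rho$. Summing over dyadic scales gives $v=\frac12|y|^2+O(|y|^{2-\gamma})$. By uniqueness and the choice of $\ell_k$, all limits coincide.

\medskip\noindent\textbf{Existence.}
Let $v_k$ solve $\MA(v_k)=\mu$ in $B_k$ with zero boundary values. Lemma~\ref{lem:stability}, applied after rescaling with $w=\frac12(|y|^2-1)$, gives $F_{v_k}(k)\le CD(\mu_k)^\omega\to0$. The previous step then produces a solution. \qed

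\section{Strong concavity on large balls}\label{sec:concavity}

The next proposition takes the place of uniform ellipticity. Its first inequality bounds $U$ from below and its second bounds $U$ from above, both on balls of radius larger than $\eta$.

\begin{proposition}\label{prop:elliptic}
Consider an $\eta$-flat pair. Let $s\ge4\eta$ and $B(z,2s)\subset B_1$. For every smooth $f$,
\begin{align}
\inf_{a\in\R}\int_{B(z,s)}|f-a|^2\,m&\le Cs^2\int_{B(z,2s)}\Gamma(f),\label{eq:poincare}\\
\int_{B(z,s)}f^2\tr U&\le C\int_{B(z,2s)}f^2\,m+C\eta^2\int_{B(z,2s)}\Gamma(f).\label{eq:trace}
\end{align}
Moreover, $cs^d\le\int_{B(z,s)}m_t\le Cs^d$ for all $t$, and $\int_{B(z,s)}\tr U\le Cs^d$.
\end{proposition}

\begin{proof}
The bounds on $\int m_t$ follow from \eqref{eq:cover}, and the last bound is \eqref{eq:trace} with $f=1$. Write $B=B(z,s)$ and $B'=B(z,2s)$.

\medskip\noindent\textbf{The Pr\'ekopa--Leindler step.}
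This is the argument of \cite[Section~5.2]{CDV}, without regularization and on a ball. Fix $t$ and let $X=B(z,s+\eta)$. By \eqref{eq:cover}, $\nabla v_t(B)\subset X$ and $\overline X\subset\nabla v_t(B')$. For $x\in X$ and $\tau\in\R$, define
\[
u_\tau(x)=\max_{y\in\overline{B'}}\big[x\cdot(y-z)-v_t(y)-\tau f(y)\big],\qquad Z(\tau)=\int_Xe^{-u_\tau(x)/M}\dd x,\qquad M=5s^2.
\]
The function $u_\tau(x)$ is jointly convex in $(x,\tau)$, and $X$ is convex. By Pr\'ekopa's theorem \cite{Pre}, $\log Z$ is concave.

For small $\tau$, the maximizer is interior and depends smoothly on $(x,\tau)$. At $\tau=0$ it is $y(x)=(\nabla v_t)^{-1}(x)$, and
\[
\partial_\tau u_\tau(x)=-f(y(x)),\qquad\partial_\tau^2u_\tau(x)=\big((D^2v_t)^{-1}\nabla f\cdot\nabla f\big)(y(x)).
\]
Let $P$ be the probability measure on $X$ with density proportional to $e^{-u_0/M}$. The inequality $(\log Z)''(0)\le0$ reads
\[
\Var_P\big(f(y(x))\big)\le M\int_X\big((D^2v_t)^{-1}\nabla f\cdot\nabla f\big)(y(x))\dd P(x).
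\]
We have $|\nabla u_0|\le2s$ and $\operatorname{diam}X\le5s/2$, so the oscillation of $u_0$ is at most $M$. The density of $P$ thus varies by a factor of at most $e$. Changing variables by $x=\nabla v_t(y)$, we find a constant $a_t$ such that
\begin{equation}\label{eq:poincare-t}
\int_B|f-a_t|^2\,m_t\le5e\,s^2\int_{B'}U_t\nabla f\cdot\nabla f.
\end{equation}

\medskip\noindent\textbf{Averaging in $t$.}
Let $a$ be the mean of $f$ on $B$ with respect to $m_0$. Since $m_0\le m_t$,
\[
|a-a_t|^2\le Cs^{-d}\int_B|f-a_t|^2\,m_0\le Cs^{-d}\int_B|f-a_t|^2\,m_t.
\]
So \eqref{eq:poincare-t} holds with $a$ in place of $a_t$ and a larger constant. Integrating in $t$ gives \eqref{eq:poincare}.

\medskip\noindent\textbf{The upper bound.}
Let $\chi$ be a cutoff equal to $1$ on $B(z,s+\eta)$ and supported in $B(z,2s-\eta)$, with $|\nabla\chi|\le C/s$. Then $\chi_t=\chi\circ\nabla v_t$ equals $1$ on $B$ and is supported in $B'$. Put $\xi(y)=y-\nabla v_t(y)$, so that $|\xi|\le\eta$. We have
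\[
\dv(U_t\xi)=\tr U_t-d\,m_t,\qquad U_t\nabla\chi_t=m_t\,(\nabla\chi)\circ\nabla v_t.
\]
Multiplying the first identity by $\chi_tf^2$ and integrating by parts gives
\[
\int\chi_tf^2\tr U_t=d\int\chi_tf^2m_t-\int f^2m_t\,\xi\cdot(\nabla\chi)\circ\nabla v_t-2\int\chi_tf\,U_t\xi\cdot\nabla f.
\]
The first two terms on the right are at most $C\int_{B'}f^2m_t$. For the third, we use
\[
2|f\,U_t\xi\cdot\nabla f|\le\tfrac12f^2\tr U_t+2\eta^2\,U_t\nabla f\cdot\nabla f.
\]
Absorbing the trace term on the left and integrating in $t$ gives \eqref{eq:trace}.
\end{proof}

\section{One-step improvement across scales (Proof of Proposition~\ref{prop:difference})}\label{sec:onestep}

\subsection{Decay of the excess}

\begin{lemma}\label{lem:onestep}
There is $C_0=C_0(d)$ with the following property. For every $\theta\in(0,1/16]$ there is $\eta\in(0,1/8]$ such that every $\eta$-flat pair satisfies $E(\theta)\le C_0\theta^2E(1)$.
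\end{lemma}

\begin{proof}
Fix $\theta$, and consider a sequence of $\eta_k$-flat pairs with $\eta_k\to0$ and $E_k(1)>0$. It suffices to show that $\liminf_kE_k(\theta)/E_k(1)\le C\theta^2$. We pass to subsequences freely, and we drop the index $k$ from $v_t,m_t,U_t,m,U,\Gamma$.

Let $f_k=(h_k-\ell_k)/\sqrt{E_k(1)}$, where $\ell_k$ is optimal for $E_k(1)$ and its constant term is chosen so that $\int_{B_{1/2}}f_k\,m=0$. By \eqref{eq:linear} and \eqref{eq:poincare},
\[
\dv(U\nabla f_k)=0,\qquad\int_{B_1}\Gamma(f_k)=1,\qquad\int_{B_{1/2}}f_k^2\,m\le C.
\]
The change of variables $x=\nabla v_t(y)$ shows that $m\dd y$ converges weakly to $\mathrm{d}y$. Hence $f_k\,m\dd y$ converges weakly in $B_{1/2}$ to $g\dd y$, for some $g$ with $\|g\|_{L^2(B_{1/2})}\le C$.

\medskip\noindent\textbf{The limit is harmonic.}
Let $\zeta\in C_c^\infty(B_{1/2})$. By Cauchy--Schwarz and Proposition~\ref{prop:elliptic},
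\[
\int_0^1\!\!\int_{B_{1/2}}|U_t\nabla f_k|\dd y\dd t\le\Big(\int_{B_{1/2}}\tr U\Big)^{1/2}\Big(\int_{B_{1/2}}\Gamma(f_k)\Big)^{1/2}\le C.
\]
We also have the identity $\dv\big(U_t\,(\nabla\zeta)\circ\nabla v_t\big)=m_t\,(\Delta\zeta)\circ\nabla v_t$. Therefore, for large $k$,
\begin{align*}
0=\int U\nabla f_k\cdot\nabla\zeta&=\int_0^1\!\!\int U_t\nabla f_k\cdot(\nabla\zeta)\circ\nabla v_t\dd y\dd t+O(\eta_k)\\
&=-\int_0^1\!\!\int f_k\,m_t\,(\Delta\zeta)\circ\nabla v_t\dd y\dd t+O(\eta_k)=-\int f_k\,m\,\Delta\zeta+O(\eta_k),
\end{align*}
with implicit constants depending on $\zeta$. Thus $g$ is harmonic, and $\|g\|_{C^2(B_{3/8})}\le C$.

\medskip\noindent\textbf{The convergence is strong.}
Fix $s\le1/16$. Cover $B_{1/4}$ by balls $B(z_j,s)$ centered in $B_{1/4}$ whose doubles have bounded overlap. Let $a_{j,k}$ be the mean of $f_k$ on $B(z_j,s)$ with respect to $m$. For large $k$, \eqref{eq:poincare} gives
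\[
\sum_j\int_{B(z_j,s)}|f_k-a_{j,k}|^2\,m\le Cs^2.
\]
By the $L^2$ bound on $f_k$, the measures $|f_k|\,m\dd y$ do not concentrate on the spheres $\partial B(z_j,s)$. So $a_{j,k}$ tends to the mean of $g$ on $B(z_j,s)$, which is within $Cs$ of all values of $g$ on that ball. It follows that $\limsup_k\int_{B_{1/4}}|f_k-g|^2m\le Cs^2$. As $s$ is arbitrary,
\begin{equation}\label{eq:strong}
\int_{B_{1/4}}|f_k-g|^2\,m\longrightarrow0.
\end{equation}

\medskip\noindent\textbf{Conclusion.}
Let $\ell$ be the first-order Taylor polynomial of $g$ at $0$. Then $|g-\ell|\le C\theta^2$ on $B_{4\theta}$. By \eqref{eq:caccioppoli} and \eqref{eq:trace}, for large $k$,
\[
\int_{B_\theta}\Gamma(f_k-\ell)\le\frac C{\theta^2}\int_{B_{2\theta}}|f_k-\ell|^2\tr U\le\frac C{\theta^2}\int_{B_{4\theta}}|f_k-\ell|^2\,m+\frac{C\eta_k^2}{\theta^2}\int_{B_{4\theta}}\Gamma(f_k-\ell).
\]
The last integral is bounded, because $\Gamma(\ell)\le C\tr U$. By \eqref{eq:strong}, the upper limit of the right-hand side is at most $C\theta^{d+2}$. Dividing by $\theta^d$ completes the proof.
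\end{proof}

\subsection{Proof of Proposition~\ref{prop:difference}}

Choose $\theta\le1/16$ with $C_0\theta^2\le\theta^{2\alpha}$. Let $\eta$ be given by Lemma~\ref{lem:onestep}, and choose $\delta\le2^{-12}$ with $6\sqrt\delta\le\eta$. After subtracting an affine function from $v_1$, it is enough to prove the bound with $\|v_1-v_0\|_{L^\infty(B_R)}$ on the right.

\medskip\noindent\textbf{Reduction to smooth pairs.}
Let $(\chi_k)$ be a sequence of mollifiers. By \cite[Theorem~1.1]{CNS}, on a ball the Dirichlet problem with smooth positive right-hand side and smooth boundary values has a convex solution that is smooth up to the boundary. Let $v_i^k$ be the solution on $B_{R/2}$ with right-hand side $\mu*\chi_k+1/k$ and boundary values $v_i*\chi_k$. Then $(v_0^k,v_1^k)$ is a smooth pair.

Let $w_k$ solve the same equation with zero boundary values. By (M1), $v_i^k\ge v_i*\chi_k+w_k$. Being convex, $v_i^k$ lies below the harmonic extension of its boundary values. By (M2), these two barriers make $(v_i^k)_k$ equicontinuous up to the boundary. By (M3) and (M1), $v_i^k\to v_i$ uniformly.

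\medskip\noindent\textbf{Iteration.}
Fix $k$ so large that $F_{v_i^k}\le2\delta$ on $[r,R/2]$, and apply the notation of Section~\ref{sec:linearized} to this pair. Let $s\in[r,R/4]$. By \eqref{eq:gradient}, the functions $s^{-2}v_i^k(s\,\cdot)$ form an $\eta$-flat pair, once suitable affine functions are subtracted. Lemma~\ref{lem:onestep} gives $E(\theta s)\le\theta^{2\alpha}E(s)$. Since $E(s)\le(s'/s)^dE(s')$ for $s\le s'$, we obtain
\[
E(2\rho)\le C(\rho/R)^{2\alpha}E(R/16).
\]
At the large scale, \eqref{eq:caccioppoli} and the bound $\int_{B_{R/8}}\tr U\le CR^d$ give $E(R/16)\le CR^{-2}\|h\|_\infty^2$. At the small scale, we use \eqref{eq:poincare} and $m\ge m_0$. This yields an affine function $\ell_k$ such that
\[
\rho^{-d}\int_{B_\rho}|v_1^k-v_0^k-\ell_k|^2\dd\MA(v_0^k)\le C\rho^2E(2\rho)\le C\Big(\frac\rho R\Big)^{2+2\alpha}\|v_1^k-v_0^k\|^2_{L^\infty(B_{R/2})}.
\]

Finally, $\MA(v_0^k)\to\mu$ weakly. The sequence $(\ell_k)$ is bounded, since otherwise a nonzero limit of the normalized $\ell_k$ would vanish on $\spt\mu\cap B_\rho$, contradicting \eqref{eq:hyperplane}. Along a subsequence $\ell_k$ converges, and lower semicontinuity on the open ball $B_\rho$ gives the claim. \qed

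\section{Poisson points (Proof of Theorem~\ref{thm:limit})}\label{sec:poisson}

\subsection{Discrepancy}

\begin{lemma}\label{lem:poisson}
Almost surely, the Poisson process satisfies $(A_2)$ with $\beta=1/(3d)$.
\end{lemma}

\begin{proof}
Call $\Phi$ admissible if $B_1\subset\Phi(B_1)$, and let $V=|\det\Phi|$. The singular values of the linear part of $\Phi$ then lie in $[1,V]$, and $|\Phi(0)|\le V$.

For fixed $\Phi$, the measure $V\mu_\Phi$ is a Poisson process of intensity $V$. Cut $[-3,3]^d$ into equal cubes of side comparable to $V^{-1/(2d)}$. Except with probability $C\exp(-cV^{1/6})$, the number of points in every cube equals its mean up to a relative error $V^{-1/6}$. On this event,
\begin{equation}\label{eq:fixed}
\Big|\int f\dd\mu_\Phi-\int f\dd y\Big|\le CV^{-1/(3d)}\Lip(f)\qquad\text{whenever }\spt f\subset B_3.
\end{equation}

For each $k$, take a net of small fixed mesh in the set of admissible maps with $2^k\le V<2^{k+1}$. It has at most $C2^{k(d^2+d)}$ elements. By Borel--Cantelli, almost surely \eqref{eq:fixed} holds on the whole net for all large $k$.

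Now let $\Phi$ be admissible, with nearest net element $\Phi'$ and $V'=|\det\Phi'|$. The map $\Psi=\Phi^{-1}\circ\Phi'$ is close to the identity, because $\Phi^{-1}$ is $1$-Lipschitz. If $\Lip(f)\le1$ and $\spt f\subset B_2$, then $f\circ\Psi$ is $2$-Lipschitz and supported in $B_3$, and
\[
\int f\dd\mu_\Phi-\int f\dd y=\frac{V'}{V}\Big(\int f\circ\Psi\dd\mu_{\Phi'}-\int f\circ\Psi\dd y\Big).
\]
This proves the bound for large $V$. The remaining maps lie in a compact set, and are covered by enlarging $K$.
\end{proof}

\subsection{Flatness of the finite-volume solutions}

We use the following case of \cite[Theorem~1.1]{GTS}. Except with probability $O(n^{-2})$, the empirical measure of $n$ independent uniform points in the unit cube is within $\infty$-Wasserstein distance $C(\log n)^{3/4}n^{-1/d}$ of the uniform measure. We condition on $\mu(Q_L)$ and apply Borel--Cantelli. Almost surely, for all large $L$, both on the cube and on the torus,
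\begin{equation}\label{eq:cost}
|\kappa_L-1|\le L^{-d/2}\log L,\qquad L^{-d}\int_{Q_L}|T_L(x)-x|^2\dd x\le(\log L)^2.
\end{equation}
From now on we fix a realization that satisfies \eqref{eq:cost} and $(A_2)$, and constants may depend on it. Put $\sigma=4/(d+2)$ and fix $\eps\in(0,\sigma/4)$.

We have $T_L=\nabla u_L$ with $u_L$ convex. On the cube this is Brenier's theorem, and we set $u_L=+\infty$ outside $\overline{Q_L}$. On the torus it is \cite{CE}. The function $v_L=\kappa_L^{1/d}u_L^*$ satisfies $\MA(v_L)=\mu$ in $B_{L/2}$, and $\partial v_L(y)=\kappa_L^{1/d}V^L_y$. We claim that
\begin{equation}\label{eq:top}
F_{v_L}(L/4)\le CL^{-\sigma+\eps}.
\end{equation}

Let $\phi(x)=L^{-2}u_L(Lx)-\frac12|x|^2$ and $\lambda=(\log L)/L$, so that $\|\nabla\phi\|_{L^2(B_{1/2})}\le\lambda$. Suppose that $\xi=\nabla\phi(x_0)\ne0$ at some $x_0\in B_{1/3}$, and let $s=\min(|\xi|,1/3)$. Monotonicity of $\nabla u_L$ gives
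\[
\nabla\phi(x)\cdot(x-x_0)\ge\xi\cdot(x-x_0)-|x-x_0|^2.
\]
Hence $|\nabla\phi|\ge|\xi|/4$ on the ball of radius $s/16$ centered at $x_0+s\xi/(4|\xi|)$, and $|\xi|^2s^d\le C\lambda^2$. For large $L$ this means that $\|\nabla\phi\|_{L^\infty(B_{1/3})}\le C\lambda^{2/(d+2)}$. For $p>d$, Morrey's inequality and interpolation give
\[
\operatorname{osc}_{B_{1/3}}\phi\le C_p\|\nabla\phi\|_{L^p(B_{1/3})}\le C_p\,\lambda^{\frac{2}{d+2}(1+\frac dp)}.
\]
For $p$ close to $d$, this is at most $CL^{-\sigma+\eps}$. Next,
\[
L^{-2}u_L^*(Ly)-\tfrac12|y|^2=\sup_x\big[-\tfrac12|x-y|^2-\phi(x)\big].
\]
The bracket is concave in $x$. For $y\in B_{1/4}$ and large $L$, it is smaller on $\partial B_{1/3}$ than at $x=y$, so the supremum is attained in $B_{1/3}$. The left-hand side therefore has oscillation at most $\operatorname{osc}_{B_{1/3}}\phi$ on $B_{1/4}$. Since $d/2\ge\sigma$, the factor $\kappa_L^{1/d}$ contributes no more than $CL^{-\sigma+\eps}$, and \eqref{eq:top} follows.

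\subsection{Convergence of the potentials and of the cells}

Let $\alpha=1-\eps$, let $\delta$ be given by Proposition~\ref{prop:difference}, and let $v=v_I$. By \eqref{eq:top} and Proposition~\ref{prop:flat}, there is $r$ such that $F_v\le\delta$ on $[r,\infty)$ and, for all large $L$, $F_{v_L}\le\delta$ on $[r,L/4]$. Fix $y\in Y$, and fix $\rho\ge r$ such that $y,y_0\in B_{\rho/8}$. Consider the seminorm
\[
[f]=\inf_\ell\Big(\sum_{z\in Y\cap B_\rho}|f(z)-\ell(z)|^2\Big)^{1/2}.
\]
Proposition~\ref{prop:difference} with $R=L/4$, together with \eqref{eq:top}, gives
\[
[v_{2L}-v_L]\le CL^{-1-\alpha}L^{2-\sigma+\eps}=CL^{-\sigma+2\eps}.
\]
By statement 2 of Theorem~\ref{thm:main}, $[v_{2^kL}-v]\to0$ as $k\to\infty$. Summing over $k$, we find affine functions $\ell_L$ such that
\begin{equation}\label{eq:rate}
\max_{z\in Y\cap B_\rho}|v_L(z)-\ell_L(z)-v(z)|\le e_L:=CL^{-\sigma+2\eps}.
\end{equation}

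To pass to the cells, let $w$ be $v$ or $v_L-\ell_L$. We claim that
\begin{equation}\label{eq:cell}
\partial w(y)=\{x:\ x\cdot(z-y)\le w(z)-w(y)\ \text{ for all }z\in Y\cap B_\rho\}.
\end{equation}
Call $\Pi$ the right-hand side; it clearly contains $\partial w(y)$. The claim is unaffected by adding an affine function to $w$, so we may assume \eqref{eq:gradient}. By \eqref{eq:cover}, $B_{\rho/4}\subset\partial w(B_{3\rho/8})$. Since $\MA(w)$ is carried by $Y$, the finitely many compact sets $\partial w(z)$ with $z\in Y\cap B_{3\rho/8}$ cover $B_{\rho/4}$ up to a null set, and hence entirely. If $x\in\Pi\cap\partial w(z)$ for such a $z$, then $w(y)=w(z)+x\cdot(y-z)$, so $x\in\partial w(y)$. Thus $\Pi\cap B_{\rho/4}=\partial w(y)$. This set is compact in $B_{\rho/4}$ and $\Pi$ is convex, which proves \eqref{eq:cell}.

In particular, $\Pi_\infty=\partial v(y)$ is a polytope of volume $\mu(\{y\})=1$, and these polytopes tile $\R^d$. Let $\Pi_L=\kappa_L^{1/d}V^L_y-\nabla\ell_L$ be the subdifferential of $v_L-\ell_L$ at $y$. By \eqref{eq:rate} and \eqref{eq:cell}, $\Pi_L$ and $\Pi_\infty$ are defined by the same finitely many normals, with offsets that differ by at most $2e_L$. An interior point $\bar x$ of $\Pi_\infty$ satisfies each constraint with $z\ne y$ strictly, so
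\[
(1-Ce_L)(\Pi_\infty-\bar x)\subset\Pi_L-\bar x\subset(1+Ce_L)(\Pi_\infty-\bar x).
\]
The two polytopes, and also their barycenters, are therefore within $Ce_L$ of each other. The same holds for the cells of $y_0$. Let $b$ be the barycenter of $\partial v(y_0)$, and set $V_y=\partial v(y)-b$. Then
\[
d_H\big(\kappa_L^{1/d}(V^L_y-b_L),\,V_y\big)\le Ce_L.
\]
By \eqref{eq:cost}, removing the factor $\kappa_L^{1/d}$ costs at most $Ce_L$. Since $\eps$ is arbitrarily small, Theorem~\ref{thm:limit} follows. \qed

\appendix
\section{Proofs of technical results}

\subsection{Proof of Lemma~\ref{lem:stability}}\label{app:stability}

Since $D(\mu)\le1$, we have $\mu(B_1)\le C$. By (M2), $|v|$ and $|w|$ are at most $C\dist(\cdot,\partial S)^{1/d}$. Fix $s\in(0,1)$, and let $f$ be one of the two functions
\[
\big((1+s)w-v-s\big)_+,\qquad\big(v-(1-s)w-s\big)_+,
\]
extended by zero outside $S$. Where $f>0$, one of $v,w$ is below $-s$, so the distance to $\partial S$ is at least $cs^d$. By convexity, $\Lip(f)\le\Lambda:=Cs^{-d}$.

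For $t>0$, apply (M1) on the open set $\{f>t\}$. It gives $\mu(\{f>t\})\ge(1+s)^d|\{f>t\}|$ in the first case, and $\mu(\{f>t\})\le(1-s)^d|\{f>t\}|$ in the second. Integrating in $t$, we get in both cases
\[
s\int f\dd y\le\Big|\int f\dd\mu-\int f\dd y\Big|\le\Lambda\,D(\mu).
\]
If $\max f\ge s$, then $\int f\dd y\ge cs^{d+1}\Lambda^{-d}$, and therefore $s^{1/\omega}\le CD(\mu)$. Hence, whenever $s>C'D(\mu)^\omega$, both functions are smaller than $s$, and $|v-w|\le Cs$. If no such $s\in(0,1)$ exists, the lemma follows from the boundedness of $v$ and $w$. \qed

\subsection{Proof of Proposition~\ref{prop:flat}}\label{app:flat}

\textbf{One step.}
Let $v$ be convex on $B_1$, with $\MA(v)=\nu$ there for a measure $\nu$ with $D(\nu)\le1$. Let $Q$ be a quadratic polynomial such that
\[
\det D^2Q=1,\qquad\|D^2Q-I\|\le\tfrac1{10},\qquad\|v-Q\|_{L^\infty(B_1)}\le\delta\le\tfrac1{50}.
\]
Subtracting an affine function, we assume that $Q$ is homogeneous. Then $S=\{v<1/4\}$ satisfies $B_{1/2}\subset S\subset B_{4/5}$. Let $w$ solve $\MA(w)=\mathrm{d}y$ in $S$, with $w=1/4$ on $\partial S$. By (M1), $|w-Q|\le\delta$ in $S$, and by Lemma~\ref{lem:stability}, $|v-w|\le CD(\nu)^\omega$.

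By (M4), $w-Q$ solves on $B_{1/3}$ a linear, uniformly elliptic equation with smooth controlled coefficients. Schauder's estimates give $\|w-Q\|_{C^3(B_{1/4})}\le C\delta$. The second-order Taylor polynomial $Q'$ of $w$ at $0$ thus satisfies, for $\theta\le1/4$,
\[
\det D^2Q'=1,\qquad\|D^2Q'-D^2Q\|\le C\delta,\qquad\|v-Q'\|_{L^\infty(B_\theta)}\le C\theta^3\delta+CD(\nu)^\omega.
\]
Fix $\theta$ so that $C\theta\le1/2$.

\medskip\noindent\textbf{Iteration.}
Constants may now depend on $K$ and $\beta$. Let $\gamma=\min(\beta\omega,1/2)$ and $\rho_k=\theta^kR$. Start from the polynomial $Q_0=\frac12|y|^2+\ell$ that realizes $F_v(R)$, and apply the step at the scales $\rho_k$, with $\nu=\mu_{\rho_k}$. We obtain polynomials $Q_k$ for which $\delta_k=\rho_k^{-2}\|v-Q_k\|_{L^\infty(B_{\rho_k})}$ satisfies
\[
\delta_{k+1}\le\tfrac12\delta_k+C\rho_k^{-\gamma},\qquad\|D^2Q_{k+1}-D^2Q_k\|\le C\delta_k.
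\]
Summing these inequalities gives
\[
\delta_k+\|D^2Q_k-I\|\le C\sum_{j\le k}\delta_j\le C\big(F_v(R)+\rho_k^{-\gamma}\big).
\]
If $\delta_*$ is small and $r_*$ is large, this bound ensures by induction that the step applies as long as $\rho_k\ge r_*$. It also bounds $F_v(\rho_k)$. Intermediate scales cost a factor $\theta^{-2}$. \qed

\subsection{Proof of Proposition~\ref{prop:matrix}}\label{app:matrix}

Constants may depend on $K$ and $\beta$. The set $\partial v(\R^d)$ has positive measure, so the domain of $v^*$ has an interior point. After subtracting an affine function, we may thus assume that $v$ is coercive, with $\min v=v(\bar y)=0$.

\medskip\noindent\textbf{Approximation by quadratics.}
For large $H$, the bounded convex set $\{v<H\}$ contains $B_1$. By John's lemma, there is an affine map $\Phi$ such that $S=\Phi^{-1}(\{v<H\})$ satisfies $B_{1/d}\subset S\subset B_1$. In particular $B_1\subset\Phi(B_1)$, and $V=|\det\Phi|\to\infty$ as $H\to\infty$.

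Let $\tilde v=V^{-2/d}(v\circ\Phi-H)$, and let $w$ solve $\MA(w)=\mathrm{d}y$ in $S$ with zero boundary values. By $(A_2)$ and Lemma~\ref{lem:stability}, $|\tilde v-w|\le CV^{-\beta\omega}$. Comparison with paraboloids gives $-\frac12\le\min w\le-\frac1{2d^2}$. Hence $H$ is comparable to $V^{2/d}$, and $|\tilde v-w|\le CH^{-a}$ for some fixed $a\in(0,1)$.

By (M2), the minimum point $z$ of $w$ is at distance at least $c$ from $\partial S$. Let $q(y)=\frac12D^2w(z)(y-z)\cdot(y-z)$. By (M4), $|w-\min w-q|\le Cq^{3/2}$ on $\{q\le c\}$. For $P=V^{2/d}q\circ\Phi^{-1}$, this gives
\[
|v-P|\le C\big(H^{-1/2}P^{3/2}+H^{1-a}\big)\qquad\text{on }\{P\le cH\}.
\]
Put $t=H^{1-a/2}$. We have found, for every large $t$, a polynomial $P_t(y)=\frac12A_t(y-z_t)\cdot(y-z_t)$ with $A_t\in\mathcal{S}$ such that
\begin{equation}\label{eq:quadratic}
|v-P_t|\le Ct^{1-a/4}\qquad\text{on }\{P_t\le4t\}.
\end{equation}

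\medskip\noindent\textbf{Convergence of the matrices.}
By \eqref{eq:quadratic} and the convexity of $v$, we have $\{P_t\le t\}\subset\{v\le2t\}$ and $\{v\le3t\}\subset\{P_t\le4t\}$ for large $t$. So \eqref{eq:quadratic} applies on the ellipsoid $\{P_t\le t\}$ both for $t$ and for $2t$, and $|P_t-P_{2t}|\le Ct^{1-a/4}$ there. Mapping this ellipsoid to the unit ball shows that
\[
(1-Ct^{-a/4})A_t\le A_{2t}\le(1+Ct^{-a/4})A_t.
\]
Thus $A_t$ converges, along $t=2^k$, to some $A\in\mathcal{S}$. Evaluating \eqref{eq:quadratic} at $\bar y$ gives $P_t(\bar y)=o(t)$, so $z_t=o(\sqrt t)$. For some $c'>0$ and all large $t=2^k$, \eqref{eq:quadratic} now yields $v=\frac12Ay\cdot y+o(t)$ on $B_{c'\sqrt t}$. This proves the proposition. \qed

\end{document}
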